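\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ai}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Edge Universality for Tensor Products]{Edge Universality for $\mathbf{GL}_N(\C)$ Tensor Products\\ in Every Semiclassical Limit}
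\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{Littlewood--Richardson process} records the highest weight of a random irreducible component of a tensor product of irreducible representations of $\GL_N(\C)$. Its global behaviour is governed by free convolution, at whatever rate the semiclassical parameter tends to zero. We prove that its fluctuations at every regular edge are given by the Airy point process. The result holds for two or more factors and for any decay rate of the semiclassical parameter. The edge may be outer or inner, and may border an empty or a fully packed region. The two extreme scalings give a Baik--Deift--Johansson theorem for outer products of representations of symmetric groups, and universality at all regular edges for sums of unitarily invariant random matrices.
\end{abstract}

\maketitle

\section{Introduction}

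\subsection{The Littlewood--Richardson process}
The irreducible rational representations $\mathbf V_\lambda$ of $\GL_N(\C)$ are indexed by signatures $\lambda=(\lambda_1\ge\dots\ge\lambda_N)\in\Z^N$. Fix $n\ge2$, and for each $N$ choose signatures $\lambda^{(1)},\dots,\lambda^{(n)}$. If $\operatorname{mult}(\nu)$ is the multiplicity of $\mathbf V_\nu$ in $\mathbf V_{\lambda^{(1)}}\otimes\dots\otimes\mathbf V_{\lambda^{(n)}}$, then
\[
\mathbb P(\nu)=\frac{\operatorname{mult}(\nu)\dim\mathbf V_\nu}{\dim\mathbf V_{\lambda^{(1)}}\cdots\dim\mathbf V_{\lambda^{(n)}}}
\]
is a probability measure on signatures. Given a semiclassical parameter $\hbar=\hbar_N>0$, the \emph{Littlewood--Richardson process} is the random configuration of particles
\[
x_j=\hbar(\nu_j-j+1),\qquad 1\le j\le N,
\]
on the lattice $\hbar\Z$. Its study goes back to Biane \cite{Bi95}, who saw in it a quantization of the spectrum of a sum of independent random Hermitian matrices.

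This analogy predicts that the extreme particles fluctuate like the extreme eigenvalues of a random matrix. The expected limit is the \emph{Airy point process} $\ai_1>\ai_2>\cdots$, the determinantal process with kernel $\int_0^\infty\Ai(x+y)\Ai(x'+y)\,dy$. Its top point $\ai_1$ has the GUE Tracy--Widom distribution. The purpose of this paper is to prove the prediction.

\subsection{Biane--Perelomov--Popov measures and free convolution}
For a signature $\lambda$, put $a_i=\hbar(\lambda_i-i+1)$ and $P(z)=\prod_i(z-a_i)$. The \emph{Biane--Perelomov--Popov (BPP) measure} of $\lambda$ is the probability measure
\[
\sigma_\lambda=\frac1N\sum_{i=1}^N\prod_{j\ne i}\Big(1+\frac{\hbar}{a_i-a_j}\Big)\delta_{a_i}.
\]
Its atoms are the particles with no right neighbour, and its Cauchy transform $G_\lambda(z)=\int(z-a)^{-1}d\sigma_\lambda(a)$ satisfies
\begin{equation}\label{eq:BPP}
1+\hbar N\,G_\lambda(z)=P(z+\hbar)/P(z).
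\end{equation}
(The opposite sign convention is used in \cite{CNS}. Passing to dual representations exchanges the two.) We write $\sigma_m^N=\sigma_{\lambda^{(m)}}$, and assume throughout:
\begin{itemize}
\item[(H)] $\hbar_N\to0$, the measures $\sigma_m^N$ are supported in a fixed compact interval, and $\sigma_m^N\to\sigma_m$ weakly for each $m$.
\end{itemize}
No rates are assumed. In particular, $\hbar_NN$ may tend to zero or to infinity.

The measure that appears in the Law of Large Numbers of Collins, Novak and \'Sniady \cite{CNS} is the free convolution $\sigma=\sigma_1\boxplus\dots\boxplus\sigma_n$. Let $G$, $G_m$, $G_m^N$ be the Cauchy transforms of $\sigma$, $\sigma_m$, $\sigma_m^N$. By the subordination theorem of Voiculescu and Biane (see \cite{BB}), there are holomorphic self-maps $\omega_m$ of the upper half-plane such that
\begin{equation}\label{eq:sub}
G_m(\omega_m(z))=G(z),\qquad \sum_{m=1}^n\omega_m(z)=z+\frac{n-1}{G(z)}.
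\end{equation}
They extend by reflection to the lower half-plane, and to a neighbourhood of infinity, where $\omega_m(z)=z+O(1)$.

\subsection{Regular edges}
Call $x\in\R$ \emph{clean} if, for each $m$, the function $\omega_m(z)$ has a finite real limit $w_m$ as $z\to x$ in the upper half-plane, and some neighbourhood of $w_m$ is disjoint from $\supp\sigma_m^N$ for all large $N$. By \eqref{eq:sub}, the number $g_x=G_m(w_m)$ is then nonzero and independent of $m$. Since $G_m'(w_m)<0$, we may invert $G_m$ near $w_m$ and define, for $g$ near $g_x$,
\begin{equation}\label{eq:K}
\K(g)=\sum_{m=1}^nG_m^{-1}(g)-\frac{n-1}{g}.
\end{equation}
We have $\K(G(z))=z$ for non-real $z$ near $x$. A clean point is a \emph{gap point} if $\K'(g_x)\ne0$, and a \emph{regular edge} if $\K'(g_x)=0\ne\K''(g_x)$.

Let $E$ be a regular edge, and put $g_*=g_E$ and $\eps=\sgn\K''(g_*)$. The points $x$ near $E$ with $\eps(x-E)>0$ are gap points. On the other side of $E$, the density of $\sigma$ vanishes like a square root.

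Define $\K_N$ by \eqref{eq:K} with $G_m^N$ in place of $G_m$. For large $N$ it has a unique critical point $g_N$ near $g_*$, and $g_N\to g_*$. The centering and scale at $E$ are
\[
E_N=\K_N(g_N),\qquad \gamma_N=\big|\tfrac12\K_N''(g_N)\big|^{1/3}\,|\theta(g_N)|^{2/3},\qquad\text{where}\quad\theta(g)=\frac1N+\hbar g.
\]

\subsection{Main results}
The sign of $\theta$ decides whether the gap next to $E$ is empty or fully packed. In the second case, it is the holes that fluctuate.

\begin{theorem}\label{thm:main}
Assume \textup{(H)}, and let $E$ be a regular edge. Let $x_0\neq E$ be such that all points of the segment from $x_0$ to $E$, other than $E$, are gap points. Suppose that no number $-1/g_x$, with $x$ in this closed segment, is a limit point of $\hbar_NN$.

Starting from $x_0$ and moving towards $E$ and beyond, let $y_1,y_2,\dots$ be the successive occupied sites of the Littlewood--Richardson process if $\theta(g_*)>0$, and the successive vacant sites if $\theta(g_*)<0$. Then, for every fixed $k$,
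\[
\Big(\eps\,\frac{y_j-E_N}{\gamma_N}\Big)_{j=1}^k\longrightarrow(\ai_1,\dots,\ai_k)
\]
in distribution as $N\to\infty$.
\end{theorem}

The condition on $\hbar_NN$ keeps the segment away from points where an empty region meets a packed one. It is automatic when $g_*>0$. The scale $\gamma_N$ is of order $(N^{-1}+\hbar)^{2/3}$.

At the top of the configuration, regularity is easy to check. Put $A_m=\limsup\hbar\lambda_1^{(m)}$, and define $\K$ on $(0,\min_mG_m(A_m+))$ using the inverse of $G_m$ on $(A_m,\infty)$.

\begin{corollary}\label{cor:top}
Assume \textup{(H)}. If $\K$ has a critical point $g_*$ in this interval, then $\K(g_*)$ is a regular edge, and
\[
\Big(\frac{\hbar\nu_j-E_N}{\gamma_N}\Big)_{j=1}^k\longrightarrow(\ai_1,\dots,\ai_k)
\]
in distribution. Such a critical point exists whenever
\begin{equation}\label{eq:criterion}
\int\frac{d\sigma_m(a)}{(A_m-a)^2}=\infty\ \text{ for all }m,\qquad\text{and}\qquad\sum_{m=1}^n\sigma_m(\{A_m\})<n-1.
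\end{equation}
\end{corollary}

Because $\hbar_N$ is arbitrary, we also obtain the boundary cases $\hbar=0$ and $N=\infty$.

\begin{corollary}\label{cor:ends}
Theorem \ref{thm:main} and Corollary \ref{cor:top} hold in the following two settings, with the condition on $\hbar_NN$ omitted.
\begin{enumerate}
\item The particles are the eigenvalues of a sum of $n$ independent unitarily invariant $N\times N$ Hermitian matrices with deterministic spectra. Here $\sigma_m^N$ is the empirical spectral measure of the $m$-th summand, eigenvalues replace $\hbar\nu_j$ and $\hbar\lambda^{(m)}_1$, and $\theta=1/N$.
\item The $\lambda^{(m)}$ are partitions, and $\nu$ is distributed according to the dimensions of the isotypic components of the outer (induction) product of the corresponding representations of symmetric groups. Here $\sigma_m^N$ is Kerov's transition measure of $\lambda^{(m)}$ dilated by $\hbar$, the integer $N$ merely indexes the sequence, and $\theta(g)=\hbar g$.
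\end{enumerate}
\end{corollary}

\subsection{Relation with previous results}
Laws of Large Numbers for tensor products were proved by Biane \cite{Bi95} for very small $\hbar$, by Bufetov and Gorin \cite{BG15} for $\hbar=1/N$, and in \cite{CNS} for all $\hbar\to0$. Biane \cite{Bi98} treated outer products. Global Gaussian fluctuations were found in \cite{BG18}, and Gorin \cite{Go} determined the local statistics inside the associated Gelfand--Tsetlin patterns. The model for Corollary \ref{cor:ends}(2) is the edge theorem for the Plancherel measure \cite{BDJ,BOO}.

The closest earlier work is by Ahn \cite{Ahn}. He proved Airy fluctuations of the largest particles for $\hbar=1/N$, and for random matrices, when each limiting measure is repeated among the factors at least a threshold number of times. He also treated two summands under further technical conditions. His method needs, besides a critical point of $\K$, a global condition coming from steepest descent. We need no such condition. For example, for matrices with the symmetric Bernoulli spectral law his threshold is $82$ summands, and he expected $3$ to suffice. In that case \eqref{eq:criterion} says precisely that $n\ge3$.

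Ji and Park \cite{JP} proved the Tracy--Widom law for the largest eigenvalue of $A+UBU^*$. They assume that the limiting densities have power-law behaviour at their upper ends, with exponents in $(-1,1)$, and that the spectra converge at rate $N^{-1+o(1)}$. Their hypotheses imply \eqref{eq:criterion}. They also cover the orthogonal group, which we do not. For $\beta$-additions of Gaussian and Laguerre ensembles, see \cite{KX}.

\subsection{Organization and proof strategy}
In Section \ref{sec:exact} we write the moments of linear statistics as integrals over small circles around $g=0$. Propositions \ref{prop:moments} and \ref{prop:det} are versions of formulas of Ahn \cite{Ahn}, which build on the difference operator method of Borodin and Corwin \cite{BC}. We then factor the integrand through two linear functionals that satisfy a summation by parts identity. Section \ref{sec:examples} contains two examples.

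To see the edge, the circles must be moved to pass near $g_*$. The difficulty is that the integrand may be exponentially large along the way, because other saddle points take over. In Section \ref{sec:continuation} we avoid this by changing the integrand \emph{before} moving the contours. On the small circles we replace it by its asymptotic series, truncated at an order proportional to the large parameter $M=(N^{-1}+\hbar)^{-1}$. Such truncations are standard for analytic symbols \cite{Sj}. The error is $e^{-\delta M}$, which is harmless because our observables have size $e^{O(M^{2/3})}$. The truncated series continues along the curve \eqref{eq:sub} and sees no other saddle point.

In Section \ref{sec:edge} we isolate the edge by taking high powers of a polynomial supplied by Runge's theorem, in the spirit of Soshnikov's moment method \cite{So}. The limiting integrals are identified in Appendix \ref{app:airy}.

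\section{Exact Formulas at the Planck Scale}\label{sec:exact}

It suffices to prove Theorem \ref{thm:main} along subsequences, so we may assume that $\hbar N\to\tau\in[0,\infty]$. The extreme atoms of $\sigma_\lambda$ are $\hbar\lambda_1$ and $\hbar(\lambda_N-\ell)$, where $\ell=\#\{i:\lambda_i>\lambda_N\}$. Twisting by a power of the determinant only translates the picture. After passing to a further subsequence, we may therefore assume that each $\lambda=\lambda^{(m)}$ satisfies
\begin{equation}\label{eq:normal}
\lambda_N=0,\qquad\lambda_1\le K/\hbar,\qquad\ell\le K/\hbar
\end{equation}
for a constant $K\ge1$, and that $\hbar\le1$. Put
\[
M=(N^{-1}+\hbar)^{-1},\qquad\nabla^\pm f(z)=\frac{f(z\pm\hbar)-f(z)}{\pm\hbar}.
\]
Then $M\to\infty$, $\theta(g)=O(1/M)$ for bounded $g$, and $\ell\le\min(N,K/\hbar)\le(K+1)M$. The letters $C,\delta$ denote positive constants, independent of $N$, which may change from line to line.

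\subsection{Moments of linear statistics}
Let $g(u)$ denote the solution of $\dot g=\theta(g)$ started at $g$, so that $\theta(g(u))=e^{\hbar u}\theta(g)$. Given points $g_1,\dots,g_k$ and complex times $c_1,\dots,c_k$, write
\[
g_r'=g_r(c_r),\qquad X_r=N\theta(g'_r),\qquad Y_r=N\theta(g_r).
\]
For two $k$-tuples $v,v'$, Cauchy's determinant formula gives
\[
\CC(v):=\prod_{r<s}\frac{(v_r-v_s)(v'_r-v'_s)}{(v'_r-v_s)(v_r-v'_s)}=\det\Big[\frac{v_r'-v_r}{v_r'-v_s}\Big]_{r,s=1}^k .
\]
If $f$ is a symmetric function, $f[\xi+X-Y]$ denotes its image under the substitution $p_j\mapsto\sum\xi_i^j+\sum X_r^j-\sum Y_r^j$ of the power sums. We put
\[
S_\lambda(g',g)=s_\lambda[1^N+X-Y]\,/\,s_\lambda(1^N),
\]
where $s_\lambda$ is the Schur function. This is a polynomial in $g,g'$, equal to $1$ when $g'=g$. Finally, for $\iota\in\{0,1\}$, define the linear statistic
\[
L(F)=\sum_{j=1}^N\nabla^-F(x_j)+\iota\,\hbar^{-1}F(-\hbar N).
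\]

\begin{proposition}\label{prop:moments}
Let $\varrho_1>\dots>\varrho_k>0$. Suppose that $-1/(\hbar N)$ lies inside all the circles $|g|=\varrho_r$ (put $\iota=1$) or outside all of them (put $\iota=0$). Suppose that the flow up to times $c_r$ moves points of $|g|\le\varrho_1$ by much less than $\varrho_k$ and the distances between the circles. Then
\[
\E\prod_{r=1}^kL(e^{c_rz})=\oint_{|g_r|=\varrho_r}\CC(g)\prod_{m=1}^nS_{\lambda^{(m)}}(g',g)\prod_{r=1}^k\exp\Big(\int_0^{c_r}\frac{du}{g_r(u)}\Big)\frac{dg_r}{2\pi i\,\theta(g_r)}.
\]
\end{proposition}

\begin{proof}
Let $\Delta$ be the Vandermonde determinant in $\xi_1,\dots,\xi_N$, and let $T_{q,i}$ multiply $\xi_i$ by $q$. The operator $\mathcal D_q=\Delta^{-1}\sum_iT_{q,i}\Delta+\iota/(q-1)$ has eigenfunction $s_\nu$. For $q=e^{\hbar c}$, the eigenvalue is
\[
\sum_jq^{\nu_j+N-j}+\frac{\iota}{q-1}=\frac{\hbar q^N}{q-1}\,L(e^{cz}).
\]
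By the residue theorem,
\[
\mathcal D_qf=\oint\prod_{i=1}^N\frac{qY-\xi_i}{Y-\xi_i}\,f[\xi+qY-Y]\,\frac{dY}{2\pi i\,(q-1)Y},
\]
where the contour encloses the $\xi_i$, and encloses $0$ if and only if $\iota=1$. Iterate this formula with $q_r=e^{\hbar c_r}=X_r/Y_r$, placing each new contour inside the previous ones. Substituting $\xi+X_s-Y_s$ for $\xi$ in $\prod_i(X_r-\xi_i)/(Y_r-\xi_i)$ produces the $(r,s)$ factor of $\CC(g)$. Now take $f=\prod_ms_{\lambda^{(m)}}=\sum_\nu\operatorname{mult}(\nu)s_\nu(\xi)$ and let $\xi\to1^N$. It remains to note that $dY/(\hbar Y)=dg/\theta(g)$ and $q^{-N}(g'/g)^N=\exp\int_0^cdu/g(u)$.
\end{proof}

\subsection{Reduction to one pair of variables}
Fix $\lambda$ satisfying \eqref{eq:normal}, and put $l_j=\lambda_j+N-j$.

\begin{proposition}\label{prop:det}
We have
\[
\CC(g)\,S_\lambda(g',g)=\det\Big[S_\lambda(g_r',g_s)\,\frac{g_r'-g_r}{g_r'-g_s}\Big]_{r,s=1}^k.
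\]
\end{proposition}

\begin{proof}
For a partition with at most $N$ rows and variables $\xi_1,\dots,\xi_{N+k}$, the formula of Moens and Van der Jeugt \cite{MV} reads
\[
s_\lambda[\xi-Y]=\frac{\det[\,\xi_a^{l_j}\mid(\xi_a-Y_s)^{-1}]}{\det[\,\xi_a^{N-j}\mid(\xi_a-Y_s)^{-1}]}.
\]
The rows are indexed by $a\le N+k$, and the two blocks of columns by $j\le N$ and $s\le k$. Put $\xi_{N+r}=X_r$, take Schur complements of the upper left $N\times N$ blocks, and let $\xi_1,\dots,\xi_N\to1$. We obtain
\[
S_\lambda(g',g)=\det[K_\lambda(X_r,Y_s)]\,/\det[K_\emptyset(X_r,Y_s)].
\]
Here $K_\lambda(X,Y)$ is $(X-Y)^{-1}$ minus the linear combination of the powers $X^{l_j}$ that makes the difference vanish to order $N$ at $X=1$. Clearly $K_\emptyset=(\frac{X-1}{Y-1})^N/(X-Y)$. The case $k=1$ gives $K_\lambda=S_\lambda K_\emptyset$, and the claim follows.
\end{proof}

\subsection{Two linear functionals}
Let $\tilde z=z/\hbar+N-1$ and $Q(\tilde z)=\prod_j(\tilde z-l_j)=\hbar^{-N}P(z)$. For $f$ holomorphic at $z=\infty$, and $X=N\theta(g)=1+\hbar Ng$, define
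\begin{align*}
\Lambda_g^+(f)&=\frac{(N-1)!}{(X-1)^{N-1}}\oint\frac{X^{\tilde z+1}f(z)}{Q(\tilde z+1)}\,\frac{d\tilde z}{2\pi i},\\
\Lambda_g^-(f)&=\frac{(X-1)^{N+1}}{N!}\sum_{w\ge0}X^{-w-1}[Qf]_+(w).
\end{align*}
The contour is a large circle, and $[Qf]_+$ is the polynomial part at infinity of $Q(\tilde z)f(z)$, as a function of $\tilde z$.

Both expressions are power series in $g$. To find their coefficients, expand $X^{\tilde z+1}$ by the binomial theorem, and expand $[Qf]_+$ in falling factorials, using
$\sum_wX^{-w-1}w(w-1)\cdots(w-j+1)=j!/(X-1)^{j+1}$ for $|X|>1$. With $\Pi_j(z)=\hbar^j\tilde z(\tilde z-1)\cdots(\tilde z-j+1)$, the coefficients of $g^j$ are
\begin{equation}\label{eq:coeff}
\begin{aligned}
\Lambda^+_{(j)}(f)&=\frac{N^j(N-1)!}{(N-1+j)!}\oint\frac{\Pi_{N-1+j}(z+\hbar)}{P(z+\hbar)}\,f(z)\,\frac{dz}{2\pi i},&&j\ge0,\\
\Lambda^-_{(j)}(f)&=\frac{N^j(N-j)!}{N!}\oint\frac{P(z)}{\Pi_{N+1-j}(z)}\,f(z)\,\frac{dz}{2\pi i},&&0\le j\le N.
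\end{aligned}
\end{equation}
Write $r_a(z)=1/(z-a)$.

\begin{lemma}\label{lem:identities}
The following identities hold.
\begin{enumerate}
\item For $k=1$, $\displaystyle S_\lambda(g',g)=\frac1{g'g}\int\Lambda^+_{g'}(r_a)\,\Lambda^-_g(r_a)\,d\sigma_\lambda(a)$.
\item $\Lambda_g^\pm((G_\lambda-g)f)=\pm\theta(g)\Lambda_g^\pm(\nabla^\pm f)$. For the minus sign, this holds modulo $g^{N+1}$.
\item $g\,\theta(g)\,\frac{d}{dg}\Lambda_g^+(1)=\Lambda_g^+(zG_\lambda-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $X=N\theta(g')$ be near $1$, and let $Y=N\theta(g)$ be large. Put
\[
H_w=\oint\frac{X^uQ(w)}{Q(u)(u-w)}\,\frac{du}{2\pi i}.
\]
This is $X^w$ minus a linear combination of the $X^{l_j}$, and it vanishes to order $N$ at $X=1$. Hence $K_\lambda=-\sum_{w\ge0}Y^{-w-1}H_w$. Since $l_N=0$, we have $H_0=0$, and so
\[
(g'/g)^NS_\lambda(g',g)=(X-Y)K_\lambda=\sum_{w\ge0}Y^{-w-1}(H_{w+1}-XH_w).
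\]
Replace $u$ by $u+1$ in $H_{w+1}$. By \eqref{eq:BPP}, $Q(u+1)/Q(u)=1+N\int(u-\tilde a)^{-1}d\sigma_\lambda(a)$, and therefore
\[
H_{w+1}-XH_w=N\int\frac{Q(w)}{w-\tilde a}\Big(\oint\frac{X^{u+1}}{Q(u+1)(u-\tilde a)}\,\frac{du}{2\pi i}\Big)d\sigma_\lambda(a).
\]
Summing over $w$ gives (1).

(2) By \eqref{eq:BPP} and a shift of the variable of integration or summation,
\[
\Lambda_g^\pm\big((1+\hbar NG_\lambda)f\big)=X\,\Lambda_g^\pm\big(f(\cdot\pm\hbar)\big).
\]
For the minus sign there is also a boundary term, which is a constant multiple of $(X-1)^{N+1}$. This is (2).

(3) The definition of $\Lambda^+$ and the identity (2) also make sense for $f=z$. Differentiating the definition gives
\[
\theta\,\tfrac{d}{dg}\Lambda_g^+(1)=\Lambda_g^+(z)+(\theta-1)\Lambda_g^+(1)/g.
\]
By (2), $g\Lambda_g^+(z)=\Lambda_g^+(zG_\lambda)-\theta\Lambda_g^+(1)$. Combining the two gives (3).
\end{proof}

From now on, we truncate the series $\Lambda_g^+$ after degree $d^+=\lfloor(K+1)/\hbar\rfloor$, and $\Lambda_g^-$ after degree $d^-=\min(d^+,N)$. Note that $d^\pm\ge M$.

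Truncation changes nothing when $f=1$, or when $f=r_a$ for an atom $a$ of $\sigma_\lambda$. Indeed, the site $a+\hbar$ is vacant, so the integrand of $\Lambda_g^+(f)$ has only simple poles, and $\Lambda_g^+(f)$ is a polynomial of degree at most $\lambda_1+1$. Also, $\Lambda^-_{(j)}(f)=0$ for $j\ge\ell+2$, because the integrand in \eqref{eq:coeff} is then a polynomial. As $zG_\lambda-1=\int a\,r_a\,d\sigma_\lambda$, parts (1) and (3) of Lemma \ref{lem:identities} remain exact. Part (2) becomes approximate.

\begin{lemma}\label{lem:crude}
There is a constant $C_*$, depending only on $K$, with the following property. Let $\varrho$ be sufficiently small, let $|g|\le\varrho$, and let $f$ be holomorphic and bounded by $1$ on $|z|\ge\varrho^{-1/2}$. Then
\[
|\Lambda_g^\pm(f)|\le C_*e^{C_*\varrho M},\qquad
\big|\Lambda_g^\pm\big((G_\lambda-g)f\mp\theta(g)\nabla^\pm f\big)\big|\le C_*2^{-M}e^{C_*\varrho M}.
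\]
\end{lemma}

\begin{proof}
Let $j\le d^\pm$. The numerical factors in \eqref{eq:coeff} are at most $e^j$. The polynomials $P$ and $\Pi_N$ share $N-\ell$ roots. Hence each rational function in \eqref{eq:coeff} is $z^{j-1}$ times at most $2\ell+j+1$ factors $(1-a/z)^{\pm1}$ with $|a|\le K+2$. Integrating over $|z|=\rho\ge2(K+2)$ gives
\[
|\Lambda^\pm_{(j)}(f)|\le C(C\rho)^je^{CM/\rho}\sup_{|z|=\rho}|f|.
\]
Take $\rho=1/(2C\varrho)$ and sum over $j$ to get the first bound. By Lemma \ref{lem:identities}(2), the second quantity equals $|g^{d+1}\Lambda^\pm_{(d)}(f(\cdot\pm\hbar))|$ with $d=d^\pm\geq M$, and the same estimate applies.
\end{proof}

\section{Two Examples}\label{sec:examples}

\subsection{The tensor square of the staircase}
Let $n=2$, $\lambda^{(1)}=\lambda^{(2)}=(N-1,\dots,1,0)$ and $\hbar=1/N$. By \eqref{eq:BPP},
\[
1+G_m^N(z)=\sqrt{\frac{z+1}{z-1}}+O(1/N),\qquad\text{so}\qquad\K(g)=2+\frac1g-\frac2{g+2}.
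\]
The critical point is $g_*=2+2\sqrt2$, and Corollary \ref{cor:top} gives
\[
\frac{\nu_j-(\frac12+\sqrt2)N}{2^{-7/6}N^{1/3}}\longrightarrow\ai_j.
\]

\subsection{The outer square of the staircase}
Now regard the same staircases as representations of symmetric groups. Their dilated transition measures have Cauchy transform $(z^2-1)^{-1/2}+O(1/N)$. Thus $\K(g)=(2\sqrt{1+g^2}-1)/g$ and $g_*=\sqrt3$, and Corollary \ref{cor:ends} gives
\[
\frac{\nu_j-\sqrt3\,N}{\frac12\,3^{1/6}N^{1/3}}\longrightarrow\ai_j.
\]
At the other critical point $g=-\sqrt3$ we have $\theta<0$. The holes at that edge are the first columns of $\nu$.

\section{Analytic Continuation}\label{sec:continuation}

\subsection{The truncated series}
In this subsection we fix $m$ and write $\lambda=\lambda^{(m)}$, so that $G_\lambda=G_m^N$. Let $U$ be an open subset of the Riemann sphere that contains $\infty$. Assume that some neighbourhood of $\overline U$ is disjoint from $\supp\sigma_m^N$ for large $N$, and that $G_m$ is locally injective on it.

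\begin{proposition}\label{prop:symbol}
For large $N$ there are holomorphic functions $\mathsf A$ on $U\times U$ and $\mathsf B$ on $U$ with the following properties.
\begin{enumerate}
\item Uniformly,
\[
\mathsf A(\omega',\omega)=\frac{G_\lambda(\omega)-G_\lambda(\omega')}{\omega'-\omega}+O(1/M),\qquad\mathsf B(\omega)=\omega G_\lambda(\omega)-1+O(1/M).
\]
\item $\mathsf A(\omega',\omega)=0$ whenever $\omega'\ne\omega$ and $G_\lambda(\omega')=G_\lambda(\omega)$.
\item For every sufficiently small $\varrho$ there is $\delta>0$ such that the following holds. Let $\varrho/4\le|g|,|g'|\le\varrho$, and let $\omega,\omega'$ be the preimages of $g,g'$ under $G_\lambda$ near $\infty$. Then $\alpha(g):=\Lambda_g^+(1)/g$ is nonzero, and
\begin{gather*}
\theta(g)\frac{d}{dg}\log\alpha(g)=\frac{\mathsf B(\omega)}g+O(e^{-\delta M}),\\
S_\lambda(g',g)=\frac{\alpha(g')}{\alpha(g)}\Big(\frac{\mathsf A(\omega',\omega)}{\mathsf A(\omega,\omega)}+O(e^{-\delta M})\Big).
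\end{gather*}
\end{enumerate}
\end{proposition}

\begin{proof}
All discs in this proof are taken in the spherical metric. Since $G_\lambda\to G_m$ uniformly near $\overline U$, there is $\rho>0$ with the following properties for large $N$ and all $\omega\in U$. The function $G_\lambda$ is holomorphic and injective on the disc of radius $4\rho$ about $\omega$, and $|G_\lambda(z)-G_\lambda(\omega)|\ge1/C$ when $\rho/2\le\dist(z,\omega)\le\rho$.

\emph{Construction.} Let $g=G_\lambda(\omega)$, and let $f$ be holomorphic and bounded by $1$ on the disc of radius $\rho$ about $\omega$. Define
\[
f_0=f,\qquad h_j=\frac{f_j-f_j(\omega)}{G_\lambda-g},\qquad f_{j+1}=\pm\theta(g)\nabla^\pm h_j,\qquad T_j^\pm[f](\omega)=f_j(\omega).
\]
On a disc of radius between $\rho/2$ and $\rho$, the maximum principle gives $\sup|h_j|\le C\sup|f_j|$. Translation by $\hbar$ moves points by at most $2\hbar$. So, by Cauchy's estimate, applying $\nabla^\pm$ costs a factor $C/s$ if the radius is decreased by $s\ge4\hbar$. Taking $j$ steps with $s=\rho/(2j)$, we find that on the disc of radius $\rho/2$,
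\begin{equation}\label{eq:gevrey}
|f_j|\le(Cj/M)^j\le e^{-j},\qquad 1\le j\le J:=\lfloor\delta_0M\rfloor.
\end{equation}
Here $\delta_0<1/2$ is a small constant, and we used $\hbar J\le\delta_0$. \emph{The constant $\delta_0$ does not depend on $\varrho$.} Each $T_j^\pm[f](\omega)$ is holomorphic in $\omega$. Put
\begin{align*}
\mathsf A(\omega',\omega)&=\sum_{i+j<J}\int T_i^+[r_a](\omega')\,T_j^-[r_a](\omega)\,d\sigma_\lambda(a),\\
\mathsf B(\omega)&=\sum_{j<J}T_j^+[zG_\lambda-1](\omega)-\theta(g).
\end{align*}
By \eqref{eq:gevrey}, the terms of positive order add up to $O(1/M)$. This proves (1).

\emph{Proof of \textup{(2)}.} The points $\omega',\omega$ are at distance at least $4\rho$, so $e(z,w)=1/(z-w)$ is holomorphic on the product of their discs. Moreover,
\[
\int r_a(z)r_a(w)\,d\sigma_\lambda(a)=\big[(G_\lambda(w)-g)-(G_\lambda(z)-g)\big]e(z,w).
\]
By construction, $T_0^\pm[(G_\lambda-g)f]=0$ and $T_j^\pm[(G_\lambda-g)f]=\pm\theta(g)T_{j-1}^\pm[\nabla^\pm f]$. Hence
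\[
\mathsf A(\omega',\omega)=-\theta(g)\sum_{i+j<J-1}(T_i^+\otimes T_j^-)\big[\nabla_w^-e+\nabla_z^+e\big].
\]
This vanishes, because $e$ depends only on $z-w$.

\emph{Proof of \textup{(3)}.} For small $\varrho$, the disc of radius $\rho/2$ about $\omega$ contains the set $|z|\ge\varrho^{-1/2}$. Apply Lemma \ref{lem:crude} to $h_j$. It shows that $\Lambda_g^\pm(f_j)$ equals $f_j(\omega)\Lambda^\pm_g(1)+\Lambda_g^\pm(f_{j+1})$ up to an error $O(e^{-j}2^{-M}e^{C_*\varrho M})$. Summing over $j<J$, and bounding $\Lambda^\pm_g(f_J)$ by \eqref{eq:gevrey}, we get
\begin{equation}\label{eq:expansion}
\Lambda_g^\pm(f)=\Lambda_g^\pm(1)\sum_{j<J}T_j^\pm[f](\omega)+O\big(e^{(C_*\varrho-\delta_0)M}\big).
\end{equation}
Take $\varrho$ so small that $8C_*\varrho<\delta_0$, and put $\alpha^-(g)=\Lambda_g^-(1)/g$. Insert \eqref{eq:expansion} into Lemma \ref{lem:identities}(1). The products $T_i^+T_j^-$ with $i+j\ge J$ are $O(e^{-J})$, so
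\begin{equation}\label{eq:S}
S_\lambda(g',g)=\alpha(g')\alpha^-(g)\mathsf A(\omega',\omega)+O\big(M^2e^{(2C_*\varrho-\delta_0)M}\big).
\end{equation}
Since $S_\lambda(g,g)=1$, the product $\alpha(g)\alpha^-(g)\mathsf A(\omega,\omega)$ is exponentially close to $1$. With Lemma \ref{lem:crude}, this gives $|\alpha(g)|^{\pm1}\le Ce^{C_*\varrho M}$. Multiplying \eqref{eq:S} by $\alpha(g)/\alpha(g')$ now yields the formula for $S_\lambda$. The formula for $\log\alpha$ follows from Lemma \ref{lem:identities}(3) and \eqref{eq:expansion}, on dividing by $\Lambda_g^+(1)$.
\end{proof}

\subsection{A piece of the spectral curve}\label{sec:curve}
We now work under the hypotheses of Theorem \ref{thm:main}, and join $\infty$ to $E$ by a narrow channel. Introduce a variable $\zeta$ by
\[
z=E+\eps\zeta^2.
\]
Choose $\beta\in(0,1)$ such that $G'(z)\ne0$ on the two rays $\zeta=(\beta\pm i)y$, $y>0$. This is possible because $G'$ has countably many zeros. Let $\mathcal T$ be the union of these rays and the segment $[0,\zeta_0]$, where $\zeta_0=|x_0-E|^{1/2}$.

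The functions $g=G(z)$ and $\omega_m(z)$ continue holomorphically from $\Re\zeta>0$, $\Im\zeta\neq0$ to a neighbourhood of $\mathcal T$, with $dg/d\zeta\ne0$ on $\mathcal T$. Along the segment, including $\zeta=0$, this follows by solving $\K(g)=E+\eps\zeta^2$ for $g$. Since $\Im G(z)$ and $\Im z$ have opposite signs, $dg/d\zeta$ has sign $-\eps$ on the segment.

Let $\Sigma$ be the Riemann surface obtained by gluing
\[
\Sigma_\infty=\{z:|z-E|>R-1\}\cup\{\infty\}\qquad\text{and}\qquad\Sigma_0=\{\zeta:\dist(\zeta,\mathcal T)<2\eta\}
\]
along $|\zeta|^2>R-1$. We take first $R$ large and then $\eta$ small, and fix a smooth metric on $\Sigma$. Then:
\begin{itemize}
\item The function $g$ is a local coordinate at every point. It vanishes only at $\infty$, and is real only at the real points of $\Sigma_\infty$ and $\Sigma_0$.
\item Since $g=G_m(\omega_m)$, each $\omega_m$ is also a local coordinate. The closure of $\omega_m(\Sigma)$ lies in a set $U$ to which Proposition \ref{prop:symbol} applies.
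\item The limit of $M\theta(g)$, which is $(1+\tau g)/(1+\tau)$ if $\tau<\infty$ and $g$ if $\tau=\infty$, does not vanish on $\Sigma\setminus\{\infty\}$. This uses the hypothesis on $\hbar_NN$.
\end{itemize}
The function $g$ need not be injective on $\Sigma$. The next lemma will show that this creates no singularities.

\begin{lemma}\label{lem:one}
If $p\ne q$ are points of $\Sigma$ with $g(p)=g(q)$, then $\omega_m(p)\ne\omega_m(q)$ for exactly one $m$.
\end{lemma}

\begin{proof}
The function $g$ is injective on $\Sigma_\infty$, and on a fixed neighbourhood $V$ of $[0,\zeta_0]$. It is real and nonzero on $[0,\zeta_0]$, small on $\Sigma_\infty$, and non-real on $\mathcal T\setminus V$. So, for small $\eta$, its values within distance $O(\eta)$ of $[0,\zeta_0]$ and at real points of $\Sigma_\infty$ are taken only once. Thus $p,q$ correspond to distinct non-real values of $z$, at which $g,\omega_m$ are the functions in \eqref{eq:sub}. They lie in the same half-plane, say the upper one. By \eqref{eq:sub}, at least one $\omega_m$ separates them.

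Use the Nevanlinna representation
\begin{equation}\label{eq:nev}
\frac1{G_m(\omega)}=\omega-\text{const}+\int\frac{d\mu_m(a)}{a-\omega},\qquad\mu_m\ge0,
\end{equation}
and put $I_m=\int|a-\omega_m|^{-2}d\mu_m(a)$. Then $\Im(1/g)=(1+I_m)\Im\omega_m$. Taking imaginary parts in \eqref{eq:sub} gives $\sum_mI_m/(1+I_m)<1$. Hence $I_mI_{m'}<1$ for $m\ne m'$, both at $p$ and at $q$. On the other hand, if $\omega_m(p)\ne\omega_m(q)$, then \eqref{eq:nev} gives
\[
\int\frac{d\mu_m(a)}{(a-\omega_m(p))(a-\omega_m(q))}=-1,
\]
so $I_m(p)I_m(q)\ge1$ by the Cauchy--Schwarz inequality. This cannot hold for two indices.
\end{proof}

\subsection{The continued integrand}
Fix $\varrho$ so small that Proposition \ref{prop:symbol}(3) holds for every factor, and that the disc $|g|\le\varrho$ about $\infty$ lies in $|z-E|>R+1$. Let $\Sigma^\circ$ be $\Sigma$ with the disc $|g|\le\varrho/4$ about $\infty$ removed. The statements below hold for large $N$, uniformly on compact subsets of $\Sigma^\circ$.

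Put $\omega_m^N=((G_m^N)^{-1}\circ G_m)(\omega_m)$, using the branch of $(G_m^N)^{-1}\circ G_m$ that converges to the identity. Thus $G_m^N(\omega_m^N)=g$. Let $\mathsf A_m,\mathsf B_m$ be given by Proposition \ref{prop:symbol}, and define
\begin{gather*}
z_N=\sum_m\omega_m^N-\frac{n-1}g,\qquad Z_N=\frac1g+\sum_m\frac{\mathsf B_m(\omega_m^N)}g=z_N+O(1/M),\\
b_m(p',p)=\frac{\mathsf A_m(\omega_m^N(p'),\omega_m^N(p))}{\mathsf A_m(\omega_m^N(p),\omega_m^N(p))}.
\end{gather*}
We have $z_N\to z$, and $z_N=\K_N(g)$ near $\zeta=0$. Let $\zeta_N\to0$ be the real point at which $g=g_N$.

Fix a constant $C_0$, and let $|c_r|\le C_0M^{2/3}$ for $1\le r\le k$. The flow $\dot g=\theta(g)$ lifts to $\Sigma^\circ$, and moves a point $p_r$ to $p_r'=p_r(c_r)$ by at most $CC_0M^{-1/3}$. Call $p=(p_1,\dots,p_k)$ \emph{separated} if its mutual distances are at least four times this bound. With $g_r=g(p_r)$ and $g'_r=g(p'_r)$, put
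\[
\Xi(p,c)=\CC(g)^{1-n}\prod_{m=1}^n\det\Big[b_m(p_r',p_s)\frac{g_r'-g_r}{g_r'-g_s}\Big]_{r,s=1}^k.
\]

\begin{lemma}\label{lem:Xi}
On separated tuples, $\Xi$ is holomorphic in $(p,c)$ and bounded. If $c_r=0$, it equals the same function of the other $k-1$ points. If all the $p_r$ tend to $\zeta=0$ as $N\to\infty$, then $\Xi-\CC(g)\to0$.
\end{lemma}

\begin{proof}
If $c_r=0$, then row $r$ of each matrix, including that of $\CC(g)$, is the $r$-th unit vector. This gives the second claim.

Fix $m$, and use $\omega=\omega_m^N$ as the variable. The zeros of $G_m^N(\omega')-G_m^N(\omega)$ are simple. So, by Proposition \ref{prop:symbol}(2), the function
\[
\hat b(\omega',\omega)=b_m\cdot\frac{\omega'-\omega}{G_m^N(\omega')-G_m^N(\omega)}
\]
is holomorphic. It is bounded, by the maximum principle on small circles in $\omega'$. The $m$-th determinant in $\Xi$ equals $\CC(\omega)W_m$, where
\[
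W_m=\prod_r\frac{g_r'-g_r}{\omega_r'-\omega_r}\cdot\frac{\det[\hat b(\omega_r',\omega_s)/(\omega_r'-\omega_s)]}{\det[1/(\omega_r'-\omega_s)]}.
\]
Multiply both determinants by $\prod_{r,s}(\omega_r'-\omega_s)$. The denominator becomes, up to sign, the product of two Vandermonde determinants. The numerator becomes holomorphic, bounded, and antisymmetric in each group of variables. Thus $W_m$ is holomorphic in its $2k$ variables, and bounded by the maximum principle. It equals $1$ when $\omega'=\omega$, so $W_m=1+O(M^{-1/3})$.

It follows that
\[
\Xi=\prod_mW_m\prod_{r<s}\frac{\EE_N(p_r,p_s)\EE_N(p_r',p_s')}{\EE_N(p_r',p_s)\EE_N(p_r,p_s')},\qquad
\EE_N(p,q)=\frac{\prod_m(\omega_m^N(p)-\omega_m^N(q))}{(g(p)-g(q))^{n-1}}.
\]
Define $\EE$ in the same way from the $\omega_m$. The ratio $\EE_N/\EE$ is a product of difference quotients of maps converging to the identity, so it is holomorphic and tends to $1$. Near a pair with $\omega_m(p)=\omega_m(q)$, the ratio $(\omega_m(p)-\omega_m(q))/(g(p)-g(q))$ is holomorphic and nonzero. By Lemma \ref{lem:one}, $\EE$ is therefore holomorphic, has a simple zero on the diagonal, and has no other zeros. So $|\EE_N(p,q)|$ is comparable to $\dist(p,q)$, which gives the first claim. The third holds because $\EE_N(p,q)/(g(p)-g(q))$ has a nonzero limit as $p,q$ tend to $\zeta=0$.
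\end{proof}

\subsection{Moving the contours}
Let $h(\zeta)=\Re\zeta-\beta|\Im\zeta|$. For small real $\rho$, consider the subset
\[
\Omega_\rho=\{|z-E|>R+\rho\}\cup\{h(\zeta)>\rho,\ \dist(\zeta,\mathcal T)<\eta-\rho\}
\]
of $\Sigma$, which contains $\infty$. Its boundary consists of two loops. One passes through $\zeta=\rho$ and $z=E-\eps(R+\rho)$. The other passes through $\zeta=\zeta_0+\eta-\rho$ and $z=E+\eps(R+\rho)$. Put
\[
\Gamma_r=\partial\Omega_{\zeta_N+rDM^{-1/3}},
\]
oriented with the domain on its left. The sets $\Omega_\rho$ are superlevel sets of a Lipschitz function. So, if the constant $D$ is large in terms of $C_0$, all tuples in $\Gamma_1\times\dots\times\Gamma_k$ are separated. Define
\[
\A(p,c)=\Xi(p,c)\prod_{r=1}^k\exp\int_0^{c_r}\big(Z_N(p_r(u))-z_N(p_r)\big)du.
\]
From now on, $\iota=1$ if $\tau=\infty$, and $\iota=0$ otherwise.

\begin{theorem}\label{thm:continued}
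Uniformly for complex $|c_r|\le C_0M^{2/3}$,
\[
\E\prod_{r=1}^kL(e^{c_rz})=\int_{\Gamma_1\times\dots\times\Gamma_k}\A(p,c)\prod_{r=1}^ke^{c_rz_N(p_r)}\frac{dg_r}{2\pi i\,\theta(g_r)}+O(e^{-\delta M}).
\]
The same holds for every subset of the indices.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:moments} with fixed radii in $(\varrho/2,\varrho)$, and then Propositions \ref{prop:det} and \ref{prop:symbol}(3). The factors $\alpha(g_r')/\alpha(g_s)$ come out of the $m$-th determinant as
\[
\prod_r\frac{\alpha(g_r')}{\alpha(g_r)}=\big(1+O(e^{-\delta M})\big)\prod_r\exp\int_0^{c_r}\frac{\mathsf B_m(\omega_m^N)}{g}(p_r(u))\,du.
\]
These exponentials are $e^{O(M^{2/3})}$. On the circles, $\CC(g)\to1$ and $1/\theta=O(M)$. This proves the formula with the circles in place of the $\Gamma_r$.

Now replace the circles by $\Gamma_1,\dots,\Gamma_k$, in this order. While $p_r$ ranges over the region between its circle and $\Gamma_r$, the tuple stays separated and $\theta(g_r)\ne0$. By Lemma \ref{lem:Xi} and Cauchy's theorem, the integral does not change.
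\end{proof}

\section{Edge Asymptotics}\label{sec:edge}

\subsection{Test functions}
Let $\mathsf K_1$ and $\mathsf K_2$ be the images under $x=\eps\zeta^2$ of the sets
\[
\{|\zeta|^2\le R,\ \Re\zeta\ge0,\ h\le0\}\qquad\text{and}\qquad\{|\zeta|^2\le R,\ h\ge0,\ \dist(\zeta,\mathcal T)\ge\eta\}.
\]
In the variable $x=z-E$, these are the regions enclosed by the two loops of $\partial\Omega_0$. Since $\beta<1$, the set $\mathsf K_1$ is a sector on which $\Re(\eps x)\le-\delta|x|$. Let $I_0$ be the segment from $0$ to $x_0-E$.

The compact sets $\mathsf K_1\cup I_0$ and $\mathsf K_2$ are disjoint and symmetric about $\R$, and their union has connected complement. By Runge's theorem, there is a real polynomial $\psi$ as close as we like to $1$ near the first set, and to $-\eps/x$ near the second. Then $\Re(\eps x\psi(x))\le-\delta|x|$ on $\mathsf K_1\cup\mathsf K_2$. For small $\delta_1>0$, the polynomial $\varphi(x)=1+\delta_1\eps x\psi(x)$ therefore satisfies
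\begin{equation}\label{eq:phi}
\varphi(0)=1,\qquad|\varphi(x)|\le1-\delta|x|\ \text{ on }\mathsf K_1\cup\mathsf K_2,\qquad\varphi>0,\ \eps\varphi'>0\ \text{ on }I_0.
\end{equation}

Let $e_\pm$ be lattice sites nearest to $E\pm R$. Let $\Y$ be the set of sites in $(e_-,e_+]$ that are occupied, if $\theta(g_*)>0$, or vacant, if $\theta(g_*)<0$.

\begin{proposition}\label{prop:limit}
Let $\kappa_r=\kappa_r(N)$ be even integers with $\kappa_r|\varphi'(0)|\gamma_N\to t_r>0$, and let $\chi_r$ be fixed polynomials. Put $f_r(z)=\chi_r(z-E_N)\,\varphi(z-E_N)^{\kappa_r}$. Then
\[
\E\prod_{r=1}^k\sum_{y\in\Y}f_r(y)\longrightarrow\prod_{r=1}^k\chi_r(0)\cdot\E\prod_{r=1}^k\sum_{j\ge1}e^{t_r\ai_j}.
\]
\end{proposition}

\begin{proof}
Note that $M^{2/3}\gamma_N$ has a positive limit, so $\kappa_r$ is of order $M^{2/3}$.

\emph{Step 1: bounds on derivatives.} Let $F_r$ be the polynomial with $\nabla^-F_r=f_r$ and $F_r(0)=0$. Put $\Phi(z)=\max(|\varphi(z-E_N)|,\frac12)$. We claim that on the disc $|z-E|\le R+2$, which contains $0$,
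\begin{equation}\label{eq:derivs}
|F_r^{(j+1)}(z)|\le C(C_1\kappa_r)^j\,\Phi(z)^{\kappa_r},\qquad j\ge0,
\end{equation}
with a constant $C_1\ge|\varphi'(0)|$. For $f_r^{(j)}$ in place of $F_r^{(j+1)}$, this is Cauchy's estimate on a circle of radius $j/\kappa_r$. That radius is bounded, since $\deg f_r=O(\kappa_r)$. The claim follows because $F_r'=\frac{\hbar\partial}{1-e^{-\hbar\partial}}f_r$, the Taylor coefficients of $x/(1-e^{-x})$ are bounded, and $\hbar\kappa_r\to0$. We now fix $C_0$ so that $C_0M^{2/3}\ge2C_1\kappa_r$ for all $r$.

\emph{Step 2: an integral formula.} Write $\A(p,c)=\sum_{\mathbf j}\A_{\mathbf j}(p)c^{\mathbf j}$. Apply $\prod_rF_r(\partial/\partial c_r)$ at $c=0$ to Theorem \ref{thm:continued}. By \eqref{eq:derivs} and Cauchy's estimate, the error is multiplied by at most $e^{CM^{2/3}}$. Hence
\begin{equation}\label{eq:poly}
\E\prod_rL(F_r)=\int\sum_{\mathbf j}\A_{\mathbf j}(p)\prod_rF_r^{(j_r)}(z_N(p_r))\frac{dg_r}{2\pi i\,\theta(g_r)}+O(e^{-\delta M}).
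\end{equation}

Let $\Gamma_r^\pm$ be the loop of $\Gamma_r$ that passes near $z=E\pm R$. Let $w_\pm$ be the winding number of $\theta(g)$ along it, so that $\int_{\Gamma_r^\pm}dg/(2\pi i\theta)=w_\pm/\hbar$. Comparison with the original circles gives $w_++w_-=\iota$. The loop $\Gamma_r^+$ starts from a real point of $\Sigma_0$, where $\theta$ has the sign of $\theta(g_*)$. It travels with $\Im g<0$ to a point where $g>0$, and returns with $\Im g>0$. So $w_+=0$ if $\theta(g_*)>0$, and $w_+=1$ if $\theta(g_*)<0$.

Put $\widetilde F_r=F_r-F_r(e_\pm)$ on $\Gamma_r^\pm$. A constant contributes to \eqref{eq:poly} only through $j_r=0$, that is, through $c_r=0$. There $\A$ reduces to the same function of the other points, by Lemma \ref{lem:Xi}. Expanding the product and using \eqref{eq:poly} for subsets of the indices, we see that replacing $F_r$ by $\widetilde F_r$ on the right of \eqref{eq:poly} replaces $L(F_r)$ on the left by
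\[
\Big(L(F_r)-\frac{\iota F_r(e_-)}\hbar\Big)-w_+\frac{F_r(e_+)-F_r(e_-)}\hbar.
\]
The constants are $e^{O(M^{2/3})}$, so the error remains exponentially small.

The first bracket is the sum of $f_r$ over the particles in $(e_-,e_+]$. If $\tau<\infty$, this is because all particles lie there for large $R$. If $\tau=\infty$, then $\nu$ has at most $nK/\hbar$ rows and columns, so the other particles fill $(-\hbar N,e_-]$ and their contribution telescopes. The last fraction is the sum of $f_r$ over all sites in $(e_-,e_+]$. We conclude that
\begin{equation}\label{eq:final}
(-1)^{kw_+}\,\E\prod_r\sum_{y\in\Y}f_r(y)=\int\sum_{\mathbf j}\A_{\mathbf j}(p)\prod_r\widetilde F_r^{(j_r)}(z_N(p_r))\frac{dg_r}{2\pi i\,\theta(g_r)}+o(1).
\end{equation}

\emph{Step 3: domination.} Let $d_r$ be $M^{1/3}$ times the distance from $p_r$ to the point $\zeta_N$. Near that point,
\[
z_N-E_N=\eps(\zeta-\zeta_N)^2\big(1+o(1)+O(|\zeta-\zeta_N|)\big),
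\]
and $\Gamma_r$ is given by $\zeta-\zeta_N=rDM^{-1/3}+\beta|y|+iy$, $y\in\R$. Away from it, $\Gamma_r\to\partial\Omega_0$ and $z_N-E_N\to z-E$. So \eqref{eq:phi} gives
\[
\Phi(z_N(p_r))^{\kappa_r}\le Ce^{-\delta d_r^2}\qquad\text{on }\Gamma_r.
\]
Integrate $F_r'$ from $e_\pm$ along the half of the loop that contains $p_r$. Since $|dz_N|\le CM^{-1/3}d_r|dp|$, we get $|\widetilde F_r|\le CM^{-2/3}e^{-\delta d_r^2}$. With \eqref{eq:derivs}, this gives
\[
|\widetilde F_r^{(j)}(z_N(p_r))|\le CM^{-2/3}(C_1\kappa_r)^je^{-\delta d_r^2},\qquad j\ge0.
\]
Next, $dz_N$ vanishes at $\zeta_N$, so $|Z_N(p_r(u))-z_N(p_r)|\le CM^{-2/3}(1+d_r)$. By Lemma \ref{lem:Xi} and Cauchy's estimate,
\[
|\A_{\mathbf j}(p)|\le C(C_0M^{2/3})^{-|\mathbf j|}\,e^{C\sum_rd_r}.
\]
Finally, $|dg/\theta|\le CM|dp|$. The term $\mathbf j$ of \eqref{eq:final} is therefore bounded by
\[
C\,2^{-|\mathbf j|}\prod_re^{Cd_r-\delta d_r^2}\,M^{1/3}|dp_r|.
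\]
So we may compute the limit term by term, with all $d_r$ bounded.

\emph{Step 4: the limit.} Put $g_r=g_N+\eps\,\theta(g_N)v_r/\gamma_N$ and $c_r=\eps\tilde c_r/\gamma_N$. In the limit, the flow sends $v_r$ to $v_r'=v_r+\tilde c_r$, and
\[
\frac{\eps(z_N-E_N)}{\gamma_N}\to v^2,\qquad\frac{\eps\gamma_N\,dg}{\theta(g)}\to dv,\qquad
\A\to\CC(v)\prod_r\exp\int_0^{\tilde c_r}\big((v_r+u)^2-v_r^2\big)du.
\]
Also $f_r(E_N+\eps\gamma_Nx)\to\chi_r(0)e^{t_rx}$, locally uniformly in $x\in\C$, and the same holds for $F_r'$. Hence
\[
(\eps\gamma_N)^{j-1}\widetilde F_r^{(j)}(z_N(p_r))\to\chi_r(0)\,t_r^{j-1}e^{t_rv_r^2},\qquad j\ge0.
\]
For $j=0$ this follows by integration, using the bounds of Step 3. The sum over $\mathbf j$ evaluates the limit of $\A$ at $\tilde c=t$. So the right side of \eqref{eq:final} tends to
\[
\prod_r\chi_r(0)\int\CC(v)\prod_r\exp\Big(\frac{(v_r+t_r)^3-v_r^3}3\Big)\frac{dv_r}{2\pi i\,t_r},\qquad v_r'=v_r+t_r.
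\]
The contours are horizontal translates of a wedge on whose sides $|\Re v|=\beta|\Im v|$. For large $D$ their spacing exceeds $\max_rt_r$. Since $\beta<1$, they may be straightened simultaneously to vertical lines.

Recall that $dg/d\zeta$ has sign $-\eps$. If $\theta(g_*)>0$, then $v$ is asymptotically a negative multiple of $\zeta-\zeta_N$, and the lines are oriented upwards. If $\theta(g_*)<0$, they are oriented downwards, which cancels the sign in \eqref{eq:final}. Lemma \ref{lem:airy} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $I$ be the segment from $x_0$ to a point slightly beyond $E$, so that $\varphi(\cdot-E_N)$ is positive and monotone on $I$. For $y\in I$, put
\[
\varsigma(y)=\frac{\log\varphi(y-E_N)}{|\varphi'(0)|\,\gamma_N}.
\]
This is an increasing function of $\eps y$. It differs from $\eps(y-E_N)/\gamma_N$ by $o(1)$ when either is bounded. It therefore suffices to show that the top points of $\varsigma(\Y\cap I)$ converge to those of the Airy process.

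The exponents $\kappa_r$ are even, so all terms in Proposition \ref{prop:limit} are nonnegative when $\chi_r\in\{1,x^2\}$. Taking one $\chi_r$ equal to $x^2$ shows that the sites outside $I$ contribute $o(1)$ when all $\chi_r=1$. Thus
\[
\E\prod_{r=1}^k\sum_{y\in\Y\cap I}e^{t_r^N\varsigma(y)}\longrightarrow\E\prod_{r=1}^k\sum_je^{t_r\ai_j},\qquad t_r^N=\kappa_r|\varphi'(0)|\gamma_N.
\]
The available values of $t_r^N$ form a grid of mesh $o(1)$. The left sides are Laplace transforms of positive measures. By convexity they are locally uniformly bounded on $(0,\infty)^k$, hence equicontinuous, and we may replace $t_r^N$ by $t_r$.

By inclusion--exclusion, the Laplace transforms of the factorial moment measures converge on $(0,\infty)^k$. So these measures, weighted by $e^{\varsigma_1+\dots+\varsigma_k}$, converge weakly. It follows that the joint moments of the numbers of points in half-lines $(x,\infty)$ converge to those of the Airy process. The latter is determinantal, with a kernel of trace class on each such half-line, so these numbers have exponential moments and are determined by their moments. They therefore converge jointly in distribution, which is the assertion. \qed

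\subsection{Proof of Corollary \ref{cor:top}}
By \eqref{eq:nev}, $1/G_m$ is concave on $(A_m,\infty)$, with derivative at least $1$. Its inverse $u_m$ is convex, with $0<u_m'\le1$ and $u_m'(\infty)=1$. Unless $\sigma_m$ is a point mass, $u_m'<1$ and $u_m''>0$. Hence
\[
u(s):=\K(1/s)=\sum_mu_m(s)-(n-1)s
\]
is convex with $u'(\infty)=1$, and any critical point is a nondegenerate minimum.

So $\K$ maps $(0,g_*)$ decreasingly onto $(E,\infty)$, where $E=\K(g_*)$. Its inverse continues to a neighbourhood of $(E,\infty)$ and to a slit disc about $E$. This inverse agrees with $G$ for large $z$, where also $\omega_m=G_m^{-1}(G)$. By the identity theorem, these equalities persist in the upper half-plane. Thus $E$ is a regular edge with $\eps=1$, and all larger points are gap points with $g_x>0$. Apply Theorem \ref{thm:main} with $x_0>\max(E,\sum_mA_m)$. Since $\nu_1\le\sum_m\lambda_1^{(m)}$, we have $y_j=x_j=\hbar\nu_j+o(\gamma_N)$.

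Now assume \eqref{eq:criterion}. The domain of $u_m$ begins at $s_m=1/G_m(A_m+)$, and $u_m'(s_m+)=\sigma_m(\{A_m\})$. Indeed, if $s_m=0$, both sides equal the limit of $(w-A_m)G_m(w)$ as $w\downarrow A_m$. If $s_m>0$, both vanish, because $G_m'(A_m+)=-\infty$.

Let $s_0=\max_ms_m$. It suffices to show that $u'(s_0+)<0$. If $s_0=0$, this is the second condition in \eqref{eq:criterion}. If $s_0=s_m>0$, then $u_m'(s_0+)=0$. The same condition shows that some other measure is not a point mass, so the remaining derivatives add up to less than $n-1$. \qed

\subsection{Proof of Corollary \ref{cor:ends}}
(1) Fix $N$, and let $\lambda^{(m)}$ consist of the integer parts of the eigenvalues of the $m$-th summand divided by $\hbar$. As $\hbar\to0$, the Littlewood--Richardson process converges in distribution to the spectrum of the sum \cite{He,CS}. By \eqref{eq:BPP}, the BPP measures and their supports converge to the empirical spectral measures and their supports.

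Choose $\hbar_N\le N^{-2}$ so small that the two configurations can be coupled to within $1/N$ with probability $1-1/N$, and that the two versions of $E_N$ and $\gamma_N$ differ by at most $1/N$. Now apply Theorem \ref{thm:main}. The gap points form an open set, so by moving $x_0$ slightly we see that no particle is near $x_0$, with probability tending to one. Hence the coupling preserves the labels $y_j$.

(2) Fix the partitions and $\hbar$, and let the rank $N'$ of the linear group tend to infinity. Then $\dim\mathbf V_\nu\sim N'^{\,|\nu|}f^\nu/|\nu|!$, where $f^\nu$ is the dimension of the representation of the symmetric group. Tensor products and outer products have the same multiplicities. So the law of $\nu$ converges in total variation to that for the outer product. By \eqref{eq:BPP}, for a partition $\lambda$ with $\ell$ rows,
\[
G_\lambda(z)\longrightarrow\frac1{z+\hbar\ell}\prod_{i\le\ell}\frac{z-a_i+\hbar}{z-a_i}.
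\]
This is the Cauchy transform of the dilated transition measure, which has the same atoms as $\sigma_\lambda$. Apply Theorem \ref{thm:main} along ranks $N'$ that grow sufficiently fast.

In both settings, the proof of Corollary \ref{cor:top} is unchanged. \qed

\appendix

\section{Moments of the Airy Process}\label{app:airy}

The following formula is a form of a computation of Okounkov \cite{Ok}; see also \cite{Ahn}. We include the derivation for completeness.

\begin{lemma}\label{lem:airy}
Let $t_1,\dots,t_k>0$ and $v_r'=v_r+t_r$. Integrating upwards along vertical lines whose mutual distances exceed $\max_rt_r$, we have
\[
\int\CC(v)\prod_{r=1}^k\exp\Big(\frac{(v_r+t_r)^3-v_r^3}3\Big)\frac{dv_r}{2\pi i\,t_r}=\E\prod_{r=1}^k\sum_{j\geq1}e^{t_r\ai_j}.
\]
\end{lemma}

\begin{proof}
A Gaussian integral over any vertical line gives
\begin{align*}
H_t(y,y')&:=\int\exp\Big(\frac{(v+t)^3-v^3}3-y(v+t)+y'v\Big)\frac{dv}{2\pi i}\\
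&\phantom{:}=\frac1{\sqrt{4\pi t}}\exp\Big(\frac{t^3}{12}-\frac{t(y+y')}2-\frac{(y-y')^2}{4t}\Big).
\end{align*}
These positive kernels form a semigroup. By \cite{Ok},
\[
H_t(y,y')=\int_\R e^{tx}\Ai(x+y)\Ai(x+y')\,dx.
\]
Consequently, $\int_{(0,\infty)^k}\det[H_{t_r}(y_r,y_s)]\,dy$ is the Laplace transform of the $k$-point correlation function of the Airy process.

Relabel so that $\Re v_1<\dots<\Re v_k$. We have $\CC(v)/\prod_rt_r=\det[(v_r+t_r-v_s)^{-1}]$, and
\[
\frac1{v_r+t_r-v_s}=\int_\R(\mathbf 1_{y>0}-\mathbf 1_{r<s})\,e^{-y(v_r+t_r-v_s)}\,dy.
\]
So the integral in the lemma equals
\[
\sum_{\pi}\sgn\pi\int_{\R^k}\prod_r(\mathbf 1_{y_r>0}-\mathbf 1_{r<\pi(r)})\,H_{t_r}(y_r,y_{\pi^{-1}(r)})\,dy,
\]
where $\pi$ runs over the permutations of $\{1,\dots,k\}$.

Expand the product. The arrows $r\to\pi(r)$ for which we choose the term $-\mathbf 1_{r<\pi(r)}$ form increasing chains, that is, a set partition of $\{1,\dots,k\}$. By the semigroup property, each block $B$ contracts to a single kernel $H_{t_B}$, where $t_B=\sum_{r\in B}t_r$. The minus signs compensate for the change in the sign of the permutation. We are left with the sum, over set partitions, of the Laplace transforms of the correlation functions at the points $(t_B)$. This is the required moment.
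\end{proof}

\end{document}
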